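\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),noitemsep,topsep=.2ex}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KH}{K\!H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bKH}{\mathbf{KH}}
\newcommand{\tK}{\widetilde K_0}
\newcommand{\Efin}{E_{\mathrm{fin}}G}
\newcommand{\Evc}{E_{\mathrm{vc}}G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\MM}{\mathfrak M}
\renewcommand{\epsilon}{\varepsilon}

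\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Swan's theorem for infinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group satisfying the Farrell--Jones conjecture. We show that every finitely generated projective $\ZZ G$-module becomes stably free over $\CC G$, and already over $\QQ^{\mathrm{ab}}G$, and we prove a companion statement for $K_1$. No number field can take the place of $\QQ^{\mathrm{ab}}$: over each of them, we construct counterexamples of order divisible by any given integer. As an application, we solve a problem of Nicholson on the ranks of projective modules.
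\end{abstract}

\maketitle

\section*{Introduction}
A theorem of Swan \cite{Swa60} says that if $G$ is a finite group and $P$ is a finitely generated projective $\ZZ G$-module, then $\QQ\otimes P$ is free over $\QQ G$. Two generalisations to infinite groups have been proposed. The first is the conjecture of Bass \cite{Bas76}, according to which $P$ has the Hattori--Stallings trace of a free module. For infinite $G$, traces do not determine classes in $K_0$, and L\"uck and Reich \cite{LR05} put forward the following stronger statement, with $k=\QQ$.

\begin{conjecture*}[integral L\"uck--Reich conjecture over a field $k$]
For every group $G$, the change of rings map
\[\tK(\ZZ G)\to\tK(kG)\]
is zero. Equivalently, every finitely generated projective $\ZZ G$-module becomes stably free over $kG$.
\end{conjecture*}

The positive results known so far do not see torsion in $K_0(kG)$. If $G$ satisfies the Farrell--Jones conjecture, then the image of the map is a torsion group \cite{LR05,BLR08a}. For arbitrary $G$, the image vanishes in the reduced $K_0$-group of the group von Neumann algebra \cite[Chapter~9]{Luc02}. Torsion does cause trouble: Lehner \cite{Leh21} disproved the conjecture over $\QQ$ by finding a class of order two in the image for the virtually cyclic group $QD_{32}*_{Q_{16}}QD_{32}$.

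Lehner's class comes from the Schur index of a quaternionic representation, and it vanishes over $\CC$. This leaves two ways in which the conjecture might be repaired. One could enlarge the field to $\CC$, or one could invert the prime $2$. To our knowledge, both versions were open even for virtually free groups. In this work, we prove the first for all groups satisfying the Farrell--Jones conjecture, and we disprove the second.

\subsection*{Main result}
We allow the coefficient rings that occur in Bass's conjecture. The basic case is $R=\ZZ$, with $k=\QQ^{\mathrm{ab}}$ or $k=\CC$.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $G$ satisfy the $K$-theoretic Farrell--Jones conjecture. Let $R\subseteq\CC$ be a subring with $R\cap\QQ=\ZZ$, and let $k\subseteq\CC$ be a field containing $R$ and all roots of unity.
\begin{enumerate}
\item The map $\tK(RG)\to\tK(kG)$ is zero.
\item Every invertible matrix over $RG$ has the same class in $K_1(kG)$ as a single unit $g\,u_1\cdots u_s$, where $g\in G$ and each $u_i$ is a unit of $kF_i$ for a finite subgroup $F_i\le G$.
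\end{enumerate}
\end{theorem*}

We do not remove the hypothesis on $G$; doing so would prove Bass's conjecture. The hypothesis is known for hyperbolic groups \cite{BLR08b}, CAT(0)-groups \cite{Weg12}, virtually solvable groups \cite{Weg15}, lattices in virtually connected Lie groups \cite{KLR16}, and mapping class groups \cite{BB19}.

\begin{corollary*}
If $G$ belongs to one of these classes, then every finitely generated projective $\ZZ G$-module becomes stably free over $\CC G$, and hence over the reduced and the maximal group $C^*$-algebra.
\end{corollary*}

The Farrell--Jones conjecture does not reduce this to Swan's theorem, because the groups $K_{-1}(\ZZ F)$ of finite subgroups $F$ contribute classes to $K_0(\ZZ G)$ which are not induced from finite subgroups. Following Carter \cite{Car80} and Lehner, we control these classes by passing to $q$-adic coefficients, where negative $K$-theory disappears. For each prime $q$, this expresses a given class through characters of finite subgroups that vanish on elements of order divisible by $q$. The expressions for different primes are unrelated to each other. The new step is Proposition~\ref{prop:intersection}, which merges them by means of the classical idempotents of localised character rings.

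\subsection*{Counterexamples: number fields}
Over a number field, the conjecture fails at every prime.

\begin{theorem*}[Theorem~\ref{thm:counter}]
Let $k$ be a number field, and let $n\ge2$. There are a finitely generated virtually free group $G$ and a finitely generated projective $\ZZ G$-module $P$ such that $\ZZ_q\otimes P\simeq\ZZ_qG$ for all primes $q$, while the class of $k\otimes P$ in $\tK(kG)$ has finite order divisible by $n$.
\end{theorem*}

As in Lehner's example, $G$ is obtained by gluing two copies of a finite group. Schur indices play no role, however. Instead, we use cyclotomic fields in which the number of primes above every rational prime is divisible by $n$.

The rank of a projective $\ZZ G$-module $P$ is that of the abelian group $\ZZ\otimes_{\ZZ G}P$. For finite $G$, Swan also showed that every class in $\tK(\ZZ G)$ contains a module of rank one. Nicholson \cite[\S2 and the final list of problems]{Nic21} asked whether this holds for all groups. The answer is negative, and there is no uniform bound.

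\begin{corollary*}[Corollary~\ref{cor:rank}]
For every $r\ge1$, there are a finitely generated virtually free group $G$ and a class in $\tK(\ZZ G)$ in which the least rank of a projective module is exactly $r$.
\end{corollary*}

The deduction uses Bergman's coproduct theorem. This way of producing modules of large rank is taken from \cite{Nic21}, where it is applied to stably free modules and traced back to Evans.

\subsection*{Outline}
Section~\ref{sec:prelims} states the results we quote. Section~\ref{sec:characters} treats projective characters, first for one prime and then for all primes together. The main theorem is proven in Section~\ref{sec:main}. Section~\ref{sec:counter} contains the counterexamples and the application to ranks; it depends only on \S\ref{sec:graphs}.

\subsection*{Notation and conventions}
Modules are left modules, and unadorned tensor products are over $\ZZ$. For a ring $A$, we put $\tK(A)=K_0(A)/\ZZ[A]$. The letters $p$ and $q$ denote primes; $\ZZ_q$ is the ring of $q$-adic integers, whereas a subscript $(p)$ means localisation at $p$. Number fields are subfields of $\CC$. An element of a finite group is $q$-singular if its order is divisible by $q$.

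\section{Algebraic preliminaries}\label{sec:prelims}

\subsection{Graphs of groups}\label{sec:graphs}
Let $k$ be a field of characteristic zero. Since group algebras of finite groups over $k$ are semisimple, Waldhausen's Mayer--Vietoris sequence takes the following form.

\begin{theorem}[\cite{Wal78}]\label{thm:Waldhausen}
Let $G$ be the fundamental group of a finite graph of finite groups, with vertex groups $G_v$ and edge groups $G_e$. Then the sequence
\[\bigoplus_eK_0(kG_e)\to\bigoplus_vK_0(kG_v)\to K_0(kG)\to0\]
is exact, where the first map is the difference of the inductions to the two ends of an edge.
\end{theorem}

\begin{theorem}[{\cite[\S2]{Ber74}}]\label{thm:Bergman}
Let $G=G_1*\cdots*G_r$. Every finitely generated projective $kG$-module is isomorphic to $\bigoplus_i\ind_{G_i}^GP_i$ for some finitely generated projective $kG_i$-modules $P_i$. Moreover, induction gives an isomorphism $\bigoplus_i\tK(kG_i)\simeq\tK(kG)$.
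\end{theorem}

For any group $G$, there are two homomorphisms $\rk,\tr\colon K_0(\QQ G)\to\QQ$ sending $[\QQ G]$ to $1$. The first is the dimension of the coinvariants. The second sends an idempotent matrix to the coefficient of $1\in G$ in the sum of its diagonal entries. By a theorem of Kaplansky, $\tr(P)>0$ for every nonzero finitely generated projective $P$; indeed, $\tr(P)$ is a von Neumann dimension, see \cite[\S1.1]{Luc02}. If $F\le G$ is finite and $W$ is a finitely generated $\QQ F$-module, then
\begin{equation}\label{eq:rk-tr}
\rk(\ind_F^GW)=\dim W_F,\qquad \tr(\ind_F^GW)=\frac{\dim W}{\#F}.
\end{equation}

\subsection{Characters}\label{sec:char-prelim}
For a finite group $F$, let $\cR(F)$ be the ring of complex virtual characters. It has subgroups
\begin{align*}
\cP_q(F)&=\{\chi\in\cR(F):\chi\text{ vanishes on all $q$-singular elements}\},\\
\cF(F)&=\{\chi\in\cR(F):\chi\text{ vanishes on }F-\{1\}\}.
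\end{align*}
The group $\cF(F)$ is generated by the regular character, as one sees from the multiplicity of the trivial character. We need three standard facts, for which see \cite[\S\S11.1, 12.3, 16.2]{Ser77}.

\begin{theorem}\label{thm:Brauer}
Let $F$ be a finite group.
\begin{enumerate}
\item A class function on $F$ is a virtual character if its restrictions to all nilpotent subgroups are.
\item If a field $k\subseteq\CC$ contains all roots of unity, then $K_0(kF)=\cR(F)$.
\item If $V\subseteq\CC$ is a complete discrete valuation ring of residue characteristic $q$, then the characters of finitely generated projective $VF$-modules lie in $\cP_q(F)$.
\end{enumerate}
\end{theorem}

\subsection{Homotopy \texorpdfstring{$K$}{K}-theory}
Weibel's homotopy $K$-groups $\KH_j(A)$ are defined for all rings $A$ and all $j\in\ZZ$, and there are natural maps $K_j(A)\to\KH_j(A)$.

\begin{theorem}[{\cite[\S\S1--2]{Wei89}}]\label{thm:KH}
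The following hold.
\begin{enumerate}
\item If $A$ is noetherian of finite global dimension, then $K_j(A)\simeq\KH_j(A)$ for all $j$, and these groups vanish for $j<0$.
\item If $I\subseteq A$ is a nilpotent ideal, then $\KH_j(A)\simeq\KH_j(A/I)$ for all $j$.
\item If $A\subseteq B$ are rings with a common two-sided ideal $I$, then there is a long exact sequence
\[\cdots\to\KH_j(A)\to\KH_j(B)\oplus\KH_j(A/I)\to\KH_j(B/I)\to\KH_{j-1}(A)\to\cdots.\]
\end{enumerate}
\end{theorem}

By (i) and (ii), an artinian ring $A$ has $\KH_0(A)=K_0(A)$ and $\KH_j(A)=0$ for $j<0$.

\subsection{Equivariant homology}\label{sec:homology}
Our references are \cite{DL98,LR05,BL06}. Let $G$ be a group. For each ring $A$, there are homology theories $H^G_*(-;\bK_A)$ and $H^G_*(-;\bKH_A)$ on $G$-CW-complexes whose values on $G/H$ are $K_*(AH)$ and $\KH_*(AH)$. There is a transformation from the first to the second, and all of this is natural in $A$. Let $\Efin$ and $\Evc$ be the classifying spaces for the families of finite and of virtually cyclic subgroups.

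\begin{definition}
The group $G$ satisfies the ($K$-theoretic) Farrell--Jones conjecture if the assembly map $H_n^G(\Evc;\bK_A)\to K_n(AG)$ is bijective for all rings $A$ and all $n$.
\end{definition}

We will only use surjectivity for $n=0,1$. The next result is unconditional. It holds because virtually cyclic groups act on trees with finite stabilisers.

\begin{theorem}[\cite{BL06}]\label{thm:BL}
For all $G$ and $A$, the map $H^G_*(\Efin;\bKH_A)\to H^G_*(\Evc;\bKH_A)$ is bijective.
\end{theorem}

If $k$ is a field of characteristic zero and $H$ is virtually cyclic, then $kH$ is noetherian of global dimension at most one. Theorem~\ref{thm:KH}(i) therefore gives
\begin{equation}\label{eq:K=KH}
H^G_*(X;\bK_k)\simeq H^G_*(X;\bKH_k)
\end{equation}
whenever $X$ has virtually cyclic stabilisers. We treat this as an identification.

A coefficient system $\mathcal M$ is a covariant functor from the orbits $G/F$ with $F$ finite to abelian groups. Induction along conjugation maps makes $\cF\subseteq\cP_q\subseteq\cR$ into coefficient systems, and likewise $\KH_j(A-)\colon G/F\mapsto\KH_j(AF)$. Let $X$ be a $G$-CW-complex with finite stabilisers. Its Bredon homology $H^G_*(X;\mathcal M)$ is computed by a complex whose $n$th term is $\bigoplus_\sigma\mathcal M(G/G_\sigma)$, where $\sigma$ runs through representatives of the orbits of $n$-cells. There is a spectral sequence
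\[E^2_{i,j}=H_i^G(X;\KH_j(A-))\ \Longrightarrow\ H^G_{i+j}(X;\bKH_A).\]
Suppose that $\KH_j(AF)=0$ for all finite $F\le G$ and all $j<0$. Then the spectral sequence lies in the first quadrant, and so it has an edge homomorphism
\begin{equation}\label{eq:edge}
e_A\colon H_n^G(X;\bKH_A)\to H_n^G(X;\KH_0(A-)),
\end{equation}
which is natural in $X$ and in such rings $A$. For $n=0$ it is bijective. For $n=1$ it is surjective, and its kernel is generated by the images of the groups $\KH_1(AG_\sigma)$, with $\sigma$ a vertex of $X$.

\section{Projective characters}\label{sec:characters}

\subsection{One prime}
The edge homomorphism \eqref{eq:edge} is in general not available for $A=\ZZ$. We show that it becomes available after completion.

\begin{lemma}\label{lem:local}
Let $V\subseteq\CC$ be a complete discrete valuation ring of residue characteristic $q$, and let $F$ be a finite group. Then $\KH_j(VF)=0$ for $j<0$, and the image of $\KH_0(VF)\to\KH_0(\CC F)=\cR(F)$ lies in $\cP_q(F)$.
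\end{lemma}
\begin{proof}
Write $\Lambda=VF$, and choose a maximal $V$-order $\MM\supseteq\Lambda$ in $\Frac(V)F$. It is noetherian and hereditary \cite[Theorem~21.4]{Rei03}. Let $I=q^a\MM$, with $a$ so large that $I\subseteq q\Lambda$. The rings $\Lambda/I$ and $\MM/I$ are artinian. By Theorem~\ref{thm:KH}, we have $\KH_j(\Lambda)=0$ for $j\le-2$, and the sequence
\[\KH_0(\Lambda)\to K_0(\MM)\oplus K_0(\Lambda/I)\to K_0(\MM/I)\to\KH_{-1}(\Lambda)\to0\]
is exact. Both $\Lambda$ and $\MM$ are $I$-adically complete, so lifting of idempotents gives
\[K_0(\MM)\simeq K_0(\MM/I),\qquad K_0(\Lambda)\simeq K_0(\Lambda/I).\]
The first isomorphism shows that $\KH_{-1}(\Lambda)=0$.

Now let $x\in\KH_0(\Lambda)$. By the second isomorphism, some $x'\in K_0(\Lambda)$ has the same image as $x$ in $K_0(\Lambda/I)$. Then $x$ and $x'$ agree in $K_0(\MM/I)$, hence in $K_0(\MM)$, and hence in $\cR(F)$. Theorem~\ref{thm:Brauer}(iii) applied to $x'$ finishes the proof.
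\end{proof}

\subsection{All primes}
For a finite group $F$, let $\epsilon_q$ be the class function that equals $0$ on $q$-singular elements and $1$ elsewhere. The following fact goes back to Frobenius.

\begin{lemma}\label{lem:epsilon}
We have $\epsilon_q\in\cR(F)[1/q]$. For $p\ne q$, multiplication by $\epsilon_q$ is an endomorphism of the coefficient system $\cR_{(p)}$ which restricts to the identity on $(\cP_q)_{(p)}$.
\end{lemma}
\begin{proof}
Let $q^a$ be the order of a Sylow $q$-subgroup of $F$. A nilpotent subgroup $E\le F$ is a product $E_q\times E'$ of a $q$-group and a group of order prime to $q$. The restriction of $q^a\epsilon_q$ to $E$ is $(q^a/\#E_q)\ind_{E'}^E1$, which is a character. Hence $q^a\epsilon_q\in\cR(F)$ by Theorem~\ref{thm:Brauer}(i).

The value of $\epsilon_q$ depends only on the order of an element. So multiplication by $\epsilon_q$ commutes with induction along every injective homomorphism. The last assertion follows from the definition of $\cP_q$.
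\end{proof}

Clearly $\bigcap_q\cP_q=\cF$. Taking homology does not usually preserve intersections, but it preserves this one.

\begin{proposition}\label{prop:intersection}
Let $X$ be a $G$-CW-complex with finite stabilisers, and let $y\in H_n^G(X;\cR)$. If $y$ is in the image of $H_n^G(X;\cP_q)$ for every prime $q$, then $y$ is in the image of $H_n^G(X;\cF)$.
\end{proposition}
\begin{proof}
An element of an abelian group is zero if it vanishes in the localisation at every prime. We apply this to the class of $y$ in the cokernel of $H_n^G(X;\cF)\to H_n^G(X;\cR)$. Localisation commutes with Bredon homology. It therefore suffices to fix $p$ and to show that the image $y_p\in H_n^G(X;\cR_{(p)})$ of $y$ comes from $H_n^G(X;\cF_{(p)})$.

For $q\ne p$, the hypothesis at $q$ and Lemma~\ref{lem:epsilon} give
\begin{equation}\label{eq:fixed}
\epsilon_q\,y_p=y_p.
\end{equation}
By the hypothesis at $p$, the class $y$ is represented by a cycle $z=(z_\sigma)_\sigma$ with $z_\sigma\in\cP_p(G_\sigma)$. Only finitely many $z_\sigma$ are nonzero. Let $S$ be the finite set of primes other than $p$ which divide $\#G_\sigma$ for one of these $\sigma$, and put
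\[z'=\Big(\prod_{q\in S}\epsilon_q\Big)z.\]
This is a cycle with coefficients in $\cR_{(p)}$, and it represents $y_p$ by \eqref{eq:fixed}.

Each $z'_\sigma$ vanishes on $q$-singular elements for all $q\in S\cup\{p\}$, and thus on all of $G_\sigma-\{1\}$. Hence $z'_\sigma\in\cF(G_\sigma)_{(p)}$. The chains with coefficients in $\cF_{(p)}$ form a subcomplex of those with coefficients in $\cR_{(p)}$, so $z'$ defines the required preimage of $y_p$.
\end{proof}

\section{The L\"uck--Reich conjecture in the presence of roots of unity}\label{sec:main}
For a field $k$ of characteristic zero, the identification \eqref{eq:K=KH} lets us write the assembly map as
\[\alpha\colon H_n^G(\Efin;\bKH_k)\to K_n(kG).\]
If $\xi$ is a class with coefficients in a ring $R$ and $R\subseteq A$, then $\xi_A$ denotes its image under change of rings.

\begin{lemma}\label{lem:lift}
Let $G$ satisfy the Farrell--Jones conjecture, and let $R$ be a subring of $k$. For every $x\in K_n(RG)$, there is a $\xi\in H_n^G(\Efin;\bKH_R)$ such that $x_k=\alpha(\xi_k)$.
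\end{lemma}
\begin{proof}
Consider the commutative diagram
\[\begin{tikzcd}[column sep=small]
K_n(RG)\ar[d] & H_n^G(\Evc;\bK_R)\ar[l,two heads]\ar[r]\ar[d] & H_n^G(\Evc;\bKH_R)\ar[d] & H_n^G(\Efin;\bKH_R)\ar[l,"\sim"']\ar[d]\\
K_n(kG) & H_n^G(\Evc;\bK_k)\ar[l]\ar[r,"\sim"] & H_n^G(\Evc;\bKH_k) & H_n^G(\Efin;\bKH_k).\ar[l,"\sim"']
\end{tikzcd}\]
The isomorphisms come from Theorem~\ref{thm:BL} and \eqref{eq:K=KH}. The bottom row, read from right to left, is $\alpha$. Lift $x$ to the second term of the top row, and let $\xi$ be the resulting element of the last term.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ satisfy the Farrell--Jones conjecture. Let $R\subseteq\CC$ be a subring with $R\cap\QQ=\ZZ$, and let $k\subseteq\CC$ be a field containing $R$ and all roots of unity.
\begin{enumerate}
\item The map $\tK(RG)\to\tK(kG)$ is zero.
\item Every element in the image of $K_1(RG)\to K_1(kG)$ is the class of a unit $g\,u_1\cdots u_s$, where $g\in G$ and $u_i\in(kF_i)^\times$ for finite subgroups $F_i\le G$.
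\end{enumerate}
\end{theorem}
\begin{proof}
Let $n\in\{0,1\}$ and $x\in K_n(RG)$. Since $x$ is described by finitely many matrices, we may assume that $R$ is a finitely generated ring. Choose $\xi$ as in Lemma~\ref{lem:lift}. By Theorem~\ref{thm:Brauer}(ii), both $\KH_0(k-)$ and $\KH_0(\CC-)$ are the coefficient system $\cR$, so we may put
\[y=e_k(\xi_k)=e_\CC(\xi_\CC)\in H_n^G(\Efin;\cR).\]

\emph{Step 1: the class $y$ comes from $H_n^G(\Efin;\cF)$.} Let $q$ be a prime. Since $R\cap\QQ=\ZZ$, there is a prime ideal $\mathfrak q$ of $R$ containing $q$. The noetherian local domain $R_{\mathfrak q}$ is dominated by a discrete valuation ring of $\Frac(R)$; let $V$ be the completion of the latter. The field $\Frac(R)$ is countable, and $\Frac(V)$ has the cardinality of the continuum. Hence the inclusion of $\Frac(R)$ into $\CC$ extends to $\Frac(V)$, and we obtain
\[R\subseteq V\subseteq\CC.\]
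(For $R=\ZZ$, this amounts to choosing an embedding $\ZZ_q\subseteq\CC$.)

By Lemma~\ref{lem:local}, the edge homomorphism $e_V$ is defined, and the map of coefficient systems $\KH_0(V-)\to\cR$ factors through $\cP_q$. By naturality, $y$ is the image of $e_V(\xi_V)$. So $y$ comes from $H_n^G(\Efin;\cP_q)$. As $q$ was arbitrary, Proposition~\ref{prop:intersection} applies.

\emph{Step 2: the case $n=0$.} Here $e_k$ is bijective, and $\alpha\circ e_k^{-1}$ is given by inducing representations from finite subgroups to $G$. By Step~1, the class $x_k=\alpha(e_k^{-1}(y))$ is an integral combination of classes induced from regular representations. Each of these equals $[kG]$, which proves (i).

\emph{Step 3: the case $n=1$.} Induction sends regular characters to regular characters, so $\cF$ is the constant coefficient system $\ZZ$. Therefore $H_1^G(X;\cF)=H_1(G\backslash X;\ZZ)$ for every $X$ with finite stabilisers. Let $EG$ be the universal free $G$-space. Every edge loop in $G\backslash\Efin$ lifts to a path in $\Efin$ joining two vertices in one orbit. Hence the $G$-map $EG\to\Efin$ induces a surjection
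\[H_1^G(EG;\cR)=H_1^G(EG;\cF)=G^{\mathrm{ab}}\twoheadrightarrow H_1^G(\Efin;\cF).\]
The edge homomorphism for $EG$ is surjective as well. By Step~1, there is thus a class in $H_1^G(EG;\bK_k)$ whose image $\eta\in H_1^G(\Efin;\bK_k)$ satisfies $e_k(\eta)=y$.

On $H_1^G(EG;\bK_k)\simeq k^\times\oplus G^{\mathrm{ab}}$, the assembly map sends $(\lambda,g)$ to the class of the unit $\lambda g$, see \cite{LR05}. So $\alpha(\eta)=[\lambda g]$ for some $\lambda\in k^\times$ and $g\in G$. The difference $\xi_k-\eta$ lies in the kernel of $e_k$, and so $\alpha(\xi_k-\eta)$ is a sum of classes from groups $K_1(kF_i)$ with $F_i$ finite. Each $kF_i$ is a product of matrix rings over $k$, so each of these classes is represented by a unit $u_i$. Absorbing $\lambda$ into one of the $u_i$, we obtain (ii).
\end{proof}

\begin{corollary}\label{cor:Banach}
Let $G$ satisfy the Farrell--Jones conjecture, and let $B$ be $\ell^1(G)$ or the reduced or maximal $C^*$-algebra of $G$. Then the image of $K_0(\ZZ G)\to K_0(B)$ is generated by $[B]$, and the image of $K_1(\ZZ G)\to K_1^{\mathrm{top}}(B)$ consists of the classes of the elements of $G$.
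\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $k=\CC$, and note that $(\CC F)^\times$ is connected for finite $F$.
\end{proof}

\section{Counterexamples over number fields}\label{sec:counter}

\subsection{The construction}
\begin{theorem}\label{thm:counter}
Let $k$ be a number field, and let $n\ge2$. There are a finitely generated virtually free group $G$ and a finitely generated projective $\ZZ G$-module $P$ with the following properties.
\begin{enumerate}
\item For every prime $q$, we have $\ZZ_q\otimes P\simeq\ZZ_qG$. In particular, $P$ has rank one.
\item The class of $k\otimes P$ in $\tK(kG)$ has finite order divisible by $n$.
\end{enumerate}
\end{theorem}

By Dirichlet's theorem, there are distinct primes $q_1,q_2,q_3\equiv1\pmod n$ which are unramified in $k$. Let $m=q_1q_2q_3$, let $\zeta$ be a primitive $m$th root of unity, and put
\[L=\QQ(\zeta),\qquad\Delta=\Gal(L/\QQ)=(\ZZ/m)^\times.\]
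No prime ramifies in $k\cap L$, so $k\cap L=\QQ$. Let $D_q\le\Delta$ be the decomposition group of a prime $q$. Write $\mathcal D$ for the finite set of subgroups arising in this way, and define
\[d=\gcd\{(\Delta:D):D\in\mathcal D\}.\]

\begin{lemma}\label{lem:index}
The integer $d$ is divisible by $n$.
\end{lemma}
\begin{proof}
The inertia group of $q$ is trivial or equal to $(\ZZ/q)^\times$, so $D_q$ is generated by two elements. The group $\Delta$ surjects onto $(\ZZ/n)^3$. The image of $D_q$ there has order dividing $n^2$, and hence index divisible by $n$. This index divides $(\Delta:D_q)$.
\end{proof}

Let $C=\langle c\rangle$ be cyclic of order $m$, and let
\[F=C\rtimes\Delta,\qquad E_D=C\rtimes D\quad(D\in\mathcal D).\]
Consider the graph of groups with two vertices, each carrying $F$, and with one edge between them for every $D\in\mathcal D$, carrying $E_D$ with its inclusion into $F$ at both ends. Let $G$ be its fundamental group. It is finitely generated and virtually free. There are two embeddings $\iota_1,\iota_2\colon F\to G$, and for each $D$ their restrictions to $E_D$ differ by an inner automorphism of $G$. We write $\iota_{1*}$ and $\iota_{2*}$ for induction along these embeddings. Then, over any coefficient ring,
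\begin{equation}\label{eq:edge-iso}
\iota_{1*}\ind_{E_D}^FW\simeq\iota_{2*}\ind_{E_D}^FW\quad\text{for every $E_D$-module $W$.}
\end{equation}

Let $N=\#F$ and $M=\ZZ[1/N][\zeta]$. The group $F$ acts on $M$, with $c$ multiplying by $\zeta$ and $\Delta$ acting by field automorphisms. As a $\ZZ[1/N]F$-module, $M$ is cyclic. It is also projective, since it is free over $\ZZ[1/N]$ and $N$ is invertible. Choose $M'$ with $M\oplus M'\simeq\ZZ[1/N]F$, and define the finitely generated projective $\ZZ[1/N]G$-module
\[Q=\iota_{1*}M\oplus\iota_{2*}M'.\]

\begin{lemma}\label{lem:locally-free}
For every prime $q$, we have $\ZZ_q\otimes Q\simeq\ZZ_q[1/N]G$.
\end{lemma}
\begin{proof}
We have $\ZZ_q\otimes M=\prod_{w\mid q}\mathcal O_w[1/N]$, where $\mathcal O_w$ is the completion of $\ZZ[\zeta]$ at the prime $w$. The group $C$ preserves each factor, and $\Delta$ permutes the factors transitively with stabiliser $D_q$. Hence $\ZZ_q\otimes M$ is induced from $E_{D_q}$. By \eqref{eq:edge-iso},
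\[\ZZ_q\otimes Q\simeq\ZZ_q\otimes\iota_{2*}(M\oplus M')\simeq\ZZ_q[1/N]G.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:patch}
There is a finitely generated projective $\ZZ G$-module $P$ such that $P[1/N]\simeq Q$ and $\ZZ_q\otimes P\simeq\ZZ_qG$ for every prime $q$.
\end{lemma}
\begin{proof}
This is the usual patching argument. Let $Z=\prod_{q\mid N}\ZZ_q$, and identify $Z\otimes Q$ with $Z[1/N]G$ by Lemma~\ref{lem:locally-free}. Let $T=Z[1/N]G/ZG$. Every element of $T$ is killed by a power of $N$, so $Z\otimes T=T$, and every subgroup of $T$ is a $Z$-submodule. Since $Q$ generates $Z\otimes Q$ over $Z$, the natural map $Q\to T$ is surjective. Define $P$ by the exact sequence
\[0\to P\to Q\to T\to0.\]
Tensoring with the flat rings $\ZZ[1/N]$ and $Z$ gives $P[1/N]\simeq Q$ and $Z\otimes P\simeq ZG$. This describes $\ZZ_q\otimes P$ for $q\mid N$, and Lemma~\ref{lem:locally-free} does so for $q\nmid N$.

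The ring $A=\ZZ[1/N]\times Z$ is faithfully flat over $\ZZ$, and $A\otimes P$ is finitely generated and projective over $AG$. Finitely many elements of $P$ generate $A\otimes P$, so they generate $P$. The same argument for the module of relations shows that $P$ is finitely presented. Finally, $P$ is flat, because
\[A\otimes\Tor_1^{\ZZ G}(-,P)\simeq\Tor_1^{AG}(A\otimes-,A\otimes P)=0.\]
A finitely presented flat module is projective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $P$ be as in Lemma~\ref{lem:patch}, so that (i) holds. In $K_0(kG)$, we have
\begin{equation}\label{eq:y}
[k\otimes P]=[kG]+y,\qquad\text{where }y=\iota_{1*}[k\otimes M]-\iota_{2*}[k\otimes M].
\end{equation}
By Lemma~\ref{lem:index}, it suffices to show that $y$ has order $d$ in $\tK(kG)$.

Let $\psi$ be the character of $k\otimes M$. The representation $\CC\otimes M$ is induced from a faithful linear character of $C$. So $\psi$ vanishes outside $C$, and
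\[\psi(c)=\operatorname{Tr}_{L/\QQ}(\zeta)=\mu(m)=-1.\]
The vanishing gives $\ind_{E_D}^F\res_{E_D}^F\psi=(\Delta:D)\psi$ for every $D\in\mathcal D$. By \eqref{eq:edge-iso}, each index $(\Delta:D)$ kills $y$. Hence $dy=0$.

For the lower bound, let $\chi$ be the character of a $k$-representation of a subgroup of $F$ containing $C$. Then $\chi(c)\in k\cap\ZZ[\zeta]=\ZZ$. For $a\in(\ZZ/m)^\times$, the value $\chi(c^a)$ is a Galois conjugate of $\chi(c)$, and therefore equal to it. All conjugates of $c$ in $F$ have the form $c^a$, so
\[(\ind_{E_D}^F\chi)(c)=(\Delta:D)\,\chi(c)\equiv0\pmod d\quad\text{for all }\chi\in K_0(kE_D).\]
By Theorem~\ref{thm:Waldhausen}, there is thus a well-defined homomorphism
\[\theta\colon K_0(kG)\to\ZZ/d,\qquad\iota_{1*}\chi_1+\iota_{2*}\chi_2\mapsto\chi_1(c).\]
It kills $[kG]$, since the regular character of $F$ vanishes at $c$. On the other hand, $\theta(y)=\psi(c)=-1$. So the order of $y$ in $\tK(kG)$ is a multiple of $d$.
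\end{proof}

\begin{remark}
Theorem~\ref{thm:main}(ii) also fails over number fields. Let $\langle t\rangle$ be infinite cyclic. Multiplication by $t$ on $P[t^{\pm1}]$ defines a class in $K_1(\ZZ[G\times\langle t\rangle])$. The Bass--Heller--Swan homomorphism $K_1(kG[t^{\pm1}])\to\tK(kG)$ sends its image to $[k\otimes P]\ne0$. But this homomorphism kills all group elements and all of $K_1(kG)$, and every finite subgroup of $G\times\langle t\rangle$ lies in $G$.
\end{remark}

\subsection{Free products}
Let $G$ and $P$ be as above. For $r\ge1$, let $G^{(r)}=G_1*\cdots*G_r$ be the free product of $r$ copies of $G$. This group is again finitely generated and virtually free.

\begin{corollary}\label{cor:abelian}
Let $k$ be a number field. Every finite abelian group embeds into the image of $\tK(\ZZ H)\to\tK(kH)$ for some finitely generated virtually free group $H$.
\end{corollary}
\begin{proof}
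The given group embeds into $(\ZZ/n)^r$ for some $n$ and $r$. By Theorems~\ref{thm:counter} and~\ref{thm:Bergman}, the image for $H=G^{(r)}$ contains $(\ZZ/n)^r$.
\end{proof}

\begin{corollary}\label{cor:rank}
Take $k=\QQ$ and any $n\ge2$, and let $P^{(r)}=\bigoplus_{i=1}^r\ind_{G_i}^{G^{(r)}}P$. The least rank of a finitely generated projective module in the class $[P^{(r)}]\in\tK(\ZZ G^{(r)})$ is exactly $r$.
\end{corollary}
\begin{proof}
The module $P^{(r)}$ has rank $r$. Let $P'$ be any finitely generated projective module in its class. By Theorem~\ref{thm:Bergman},
\[\QQ\otimes P'\simeq\bigoplus_{i=1}^r\ind_{G_i}^{G^{(r)}}P_i,\]
where each $P_i$ is a finitely generated projective $\QQ G$-module with the same class in $\tK(\QQ G)$ as $\QQ\otimes P$. That class is nonzero, so $P_i\ne0$.

With $y$ as in \eqref{eq:y}, write $[P_i]=y+m_i[\QQ G]$ for some $m_i\in\ZZ$. By \eqref{eq:rk-tr}, both $\rk$ and $\tr$ vanish on $y$. Hence $\rk(P_i)=m_i=\tr(P_i)$, and this integer is positive by Kaplansky's theorem. The rank of $P'$ is therefore $m_1+\cdots+m_r\ge r$.
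\end{proof}

\end{document}
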